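\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Beta}{\mathrm{Beta}}

\title{Tomography and curvature: on the Baernstein--Loss conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In 1997, Baernstein and Loss conjectured the exact $L^p\to L^q$ norm of the $k$-plane transform on $\dR^n$ for $1<q\le n+1$. We prove their conjecture in full for the Radon transform ($k=n-1$). For every other $k$, we prove it for all integer $q$ and for all real $q\le 1+n/2$. We also prove it for radial non-increasing functions, with no restriction on the parameters. This last result, which yields the integer case, adapts the curvature method of Caputo, M\"unch and Salez: a coupling shows that the optimality equation contracts a projective version of the log-Lipschitz constant. For general functions, the conjecture remains open when $k\le n-2$ and $q$ is a non-integer larger than $1+n/2$. As applications, we obtain a sharp entropy inequality for Dirichlet distributions, a fractional version of Bliss's inequality, and a Shearer-type inequality for dependent directions.
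\end{abstract}

\section{Introduction}

\paragraph{The $k$-plane inequality.} Fix integers $1\le k<n$. Let $\cG$ be the set of $k$-dimensional subspaces of $\dR^n$, with its invariant probability measure $dE$. The \emph{$k$-plane transform} of a function $f$ on $\dR^n$, and its norms, are given by
\[
Tf(E,y):=\int_E f(y+u)\,du\quad(y\in E^\perp),\qquad
\|Tf\|_q^q:=\int_{\cG}\int_{E^\perp}|Tf(E,y)|^q\,dy\,dE.
\]
This is the X-ray transform when $k=1$ and the Radon transform when $k=n-1$. Apart from the trivial case $p=q=1$, the operator $T$ is bounded from $L^p$ to $L^q$ exactly when
\begin{equation}\label{exponents}
p=\frac{n+\nu}{k+\nu},\qquad q=\frac{n+\nu}{\nu}\qquad\text{for some }\nu\in[1,\infty),
\end{equation}
see \cite{OS,Drury,Christ84}. Thus $q$ ranges over $(1,n+1]$. Conjugate exponents will be marked with a prime.

\paragraph{The conjectured constant.} For $d\ge1$, set
\begin{equation}\label{Z}
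Z_d:=\int_{\dR^d}(1+|x|^2)^{-\frac{d+\nu}2}dx
=\int_{\{z\in\dR^d:|z|<1\}}(1-|z|^2)^{\frac\nu2-1}dz
=\frac{\pi^{d/2}\,\Gamma(\frac\nu2)}{\Gamma(\frac{d+\nu}2)}.
\end{equation}
The function $f_0(x):=(1+|x|^2)^{-(k+\nu)/2}$ has transform $Z_k(1+|y|^2)^{-\nu/2}$, and one finds $\|f_0\|_p^p=Z_n$ and $\|Tf_0\|_q^q=Z_k^{q-1}Z_n$. Baernstein and Loss \cite{BL} conjectured that $f_0$ is always extremal, that is,
\begin{equation}\label{BL}
\|Tf\|_q\le C_\star\|f\|_p,\qquad\text{where}\qquad
C_\star:=\frac{\|Tf_0\|_q}{\|f_0\|_p}=\left(\frac{Z_k^{\,n}}{Z_n^{\,k}}\right)^{\frac1{n+\nu}}.
\end{equation}

\paragraph{Main result.} We establish this inequality in the following cases.

\begin{theorem}[Main result]\label{th:main}
Let $p,q$ be as in \eqref{exponents} and let $f\in L^p(\dR^n)$. The sharp inequality \eqref{BL} holds under any one of the following conditions:
\begin{enumerate}[(i)]
\item $f$ is radial and non-increasing;
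\item $q$ is an integer;
\item $q\le 1+n/2$;
\item $k=n-1$.
\end{enumerate}
\end{theorem}

\paragraph{Relation to previous works.} Baernstein and Loss divided their problem into two conjectures: a radial inequality, and the rearrangement inequality
\begin{equation}\label{rearr}
\|Tf\|_q\le\|Tf^*\|_q,
\end{equation}
where $f^*$ is the symmetric decreasing rearrangement of $f$. An argument of Christ \cite{Christ84} gives \eqref{rearr} for integer $q$. When $k=2$, the radial problem reduces to an inequality of Bliss \cite{Bliss}, and this gave \eqref{BL} for $k=2$ and integer $q$ in \cite{BL}. The case $q=2$ is an instance of Lieb's sharp Hardy--Littlewood--Sobolev inequality \cite{Lieb}. The endpoint $q=n+1$ was settled by Christ \cite{Christ14} for $k=n-1$ and by Drouot \cite{Drouot} for all $k$; see also \cite{Flock} for uniqueness and \cite{Rubin} for geometric consequences. These are all the earlier cases of which we are aware. Theorem~\ref{th:main} goes beyond them in three respects:
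\begin{enumerate}
\item It determines the norm of the Radon transform for every exponent and dimension.
\item It solves the radial problem without the conformal symmetry of $q=2$, the affine symmetry of $q=n+1$, or the differential equation available for $k=2$.
\item For every $k$, it covers a whole interval of exponents without relying on \eqref{rearr}.
\end{enumerate}

\paragraph{The role of curvature.} The radial problem concerns a pair of adjoint Markov operators. Fix $a,b,c>0$, put $s:=a+b+c$, and let $(U,V-U,1-V)$ have the Dirichlet law with parameters $(a,b,c)$. Then $U\sim\Beta(a,b+c)$ and $V\sim\Beta(a+b,c)$. The two conditional expectation operators are
\begin{align*}
P^\star F(v)&:=\EE[F(U)\mid V=v]=\EE[F(vB)], & B&\sim\Beta(a,b),\\
PG(u)&:=\EE[G(V)\mid U=u]=\EE[G(1-(1-u)B')], & B'&\sim\Beta(c,b).
\end{align*}
Norms of functions of $u$ and $v$ are taken under the laws of $U$ and $V$, respectively. Part (i) of Theorem~\ref{th:main} is the case $(a,b,c)=(\frac\nu2,\frac k2,\frac{n-k}2)$ of the next statement.

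\begin{theorem}\label{th:beta}
Let $p=s/(a+b)$ and $q=s/a$. If $F\colon(0,1)\to[0,\infty)$ is such that $u^{a+b}F(u)$ is non-decreasing, then
\begin{equation}\label{hyper}
\|P^\star F\|_q\le\|F\|_p.
\end{equation}
\end{theorem}

The idea of the proof comes from the work of Caputo, M\"unch and Salez \cite{CMS} on entropy contraction for finite Markov chains, extended to Brascamp--Lieb inequalities in \cite{CS}. They observe that an optimizer solves $(1-\alpha)\log F=P\log P^\star F$, and compare the Lipschitz constants of the two sides. The nonlinear map $\log F\mapsto\log P^\star F$ is controlled by a coupling that almost surely does not increase distances, a property known as non-negative sectional curvature.

Our kernels have this property for the distance $|u-u'|$. However, our optimality equation contains an expanding factor $(q-1)/(p-1)$, which this alone cannot absorb. We therefore measure the slope of $\log F$ against the family $-\log(1+\tau u)$, $\tau\ge0$, instead of against linear functions. The two kernels commute, up to weights, with the projective maps of $(0,1)$. This provides one coupling for each $\tau$, and these couplings cancel the expanding factor exactly.

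\paragraph{Other ingredients.} Comparison with a one-parameter family of solutions is also the principle of the method of moving spheres \cite{LZ}. The proof of (iii) belongs to the mass transport approach to sharp inequalities \cite{Barthe,CNV}, and is related to Serre's argument for divergence-free tensors \cite{Serre}. It restricts a single Brenier potential to all $k$-planes. The proof of (iv) follows Busemann's proof of his intersection inequality \cite{Busemann}. A power of a determinant is left over when $\nu>1$, and we control it with a theorem on log-concave polynomials \cite{ALOV,BH}.

\paragraph{The remaining exponents.} We do not prove \eqref{BL} for general $f$ when $k\le n-2$ and $q\in(1+\frac n2,n+1)$ is not an integer. For the X-ray transform in $\dR^3$, for example, the exponents left open are $q\in(\frac52,3)\cup(3,4)$. By Theorem~\ref{th:main}(i), the rearrangement inequality \eqref{rearr} would suffice to complete the conjecture.

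\section{Proof of the main result}

We may assume that $f\ge0$ and, by monotone convergence, that $f$ is bounded with compact support. Since $\|Tf\|_q^q\le\|Tf\|_\infty^{q-1}\|f\|_1$, both sides of \eqref{BL} are continuous under $L^1$ convergence of uniformly bounded functions supported in a fixed ball.

\subsection{Radial functions}

In this subsection, $a,b,c>0$ are arbitrary and $p,q$ are as in Theorem~\ref{th:beta}, so that
\begin{equation}\label{pq}
p-1=\frac c{a+b},\qquad q-1=\frac{b+c}a,\qquad \frac{b+c}p=b+\frac cq.
\end{equation}
For $\tau>-1$, define a weight and an increasing bijection of $(0,1)$ by
\[
w_\tau(u):=\frac1{1+\tau u},\qquad\psi_\tau(u):=\frac{(1+\tau)u}{1+\tau u}.
\]

\begin{lemma}[Projective covariance]\label{lm:proj}
Let $h\ge0$ be measurable and let $W\sim\Beta(\alpha,\beta)$. Then
\begin{align}
\EE\big[w_\tau(W)^{\alpha+\beta}\,h(\psi_\tau(W))\big]&=(1+\tau)^{-\alpha}\,\EE[h(W)],\label{beta}\\
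P^\star\big(w_\tau^{a+b}\cdot h\circ\psi_\tau\big)&=w_\tau^a\cdot(P^\star h)\circ\psi_\tau,\label{cov1}\\
P\big(w_\tau^{b+c}\cdot h\circ\psi_\tau\big)&=(1+\tau)^{-b}\,w_\tau^c\cdot(Ph)\circ\psi_\tau.\label{cov2}
\end{align}
\end{lemma}
\begin{proof}
We have $1-\psi_\tau(u)=(1-u)w_\tau(u)$ and $\psi_\tau'=(1+\tau)w_\tau^2$. Hence
\[
\psi_\tau(u)^{\alpha-1}(1-\psi_\tau(u))^{\beta-1}\psi_\tau'(u)
=(1+\tau)^\alpha w_\tau(u)^{\alpha+\beta}u^{\alpha-1}(1-u)^{\beta-1},
\]
which proves \eqref{beta}. For \eqref{cov1}, note that $w_\tau(vB)=w_{\tau v}(B)$ and $\psi_\tau(vB)=\psi_\tau(v)\psi_{\tau v}(B)$, and apply \eqref{beta} to $B$ with parameter $\tau v$. For \eqref{cov2}, put $V_u:=1-(1-u)B'$ and define $\lambda>-1$ by $1+\lambda=(1+\tau u)/(1+\tau)$. Then
\[
w_\tau(V_u)=\frac{w_\lambda(B')}{1+\tau},\qquad 1-\psi_\tau(V_u)=(1-\psi_\tau(u))\,\psi_\lambda(B'),
\]
and we apply \eqref{beta} to $B'$ with parameter $\lambda$.
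\end{proof}

For a non-negative function $F$ on $(0,1)$, our substitute for the Lipschitz constant of $\log F$ is
\[
L(F):=\inf\{\tau\ge0:\ u\mapsto(1+\tau u)F(u)\text{ is non-decreasing}\}\in[0,\infty].
\]
For smooth positive $F$, the condition reads $-(\log F)'\le\tau/(1+\tau u)$. The admissible values of $\tau$ form a closed half-line, possibly empty. In particular, $L(F)=0$ if and only if $F$ is non-decreasing. Multiplying $F$ by a positive constant does not change $L(F)$.

\begin{lemma}[Projective sectional curvature]\label{lm:curv}
For measurable $F,G\ge0$ and $\eta\in(0,1)$,
\[
L\big((P^\star F)^{\frac1a}\big)\le L\big(F^{\frac1{a+b}}\big),\qquad
L\big((PG)^{\frac1c}\big)\le L\big(G^{\frac1{b+c}}\big),\qquad
L(F^\eta)\le\eta L(F).
\]
\end{lemma}
\begin{proof}
Suppose that $\tau:=L(F^{1/(a+b)})$ is finite. Then $F=w_\tau^{a+b}\cdot h\circ\psi_\tau$ with $h$ non-decreasing. Using the same variable $B$ for all starting points $v$ gives an order-preserving coupling, so $P^\star h$ is non-decreasing. By \eqref{cov1}, so is $(1+\tau v)^aP^\star F(v)$. This is the first claim, and the second follows in the same way from \eqref{cov2}. For the third, write
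\[
(1+\eta\tau u)F(u)^\eta=\big[(1+\tau u)F(u)\big]^\eta\cdot\frac{1+\eta\tau u}{(1+\tau u)^\eta},
\]
and observe that the last factor is non-decreasing for $\tau\ge0$.
\end{proof}

To gain both compactness and strict contraction, fix $r>p$ and $\tau_0\in(0,\infty)$. We maximize
\[
\cR(F):=\frac{\|P^\star F\|_q}{\|F\|_r}\qquad\text{over}\qquad
\cK:=\Big\{F\ge0:\ L\big(F^{\frac1{a+b}}\big)\le\tau_0,\ \ 0<\|F\|_r<\infty\Big\}.
\]
The next lemma shows that the constraint produces no extra term in the optimality equation.

\begin{lemma}[Optimizers]\label{lm:opt}
The functional $\cR$ has a maximizer $F$ on $\cK$ such that, for some $\kappa>0$,
\begin{equation}\label{EL}
F^{r-1}=\kappa\,P\big((P^\star F)^{q-1}\big)\qquad\text{on }(0,1).
\end{equation}
\end{lemma}
\begin{proof}
The constants $C$ below depend only on $a,b,c,r,\tau_0$. Let $F\in\cK$ with $\|F\|_r\le1$. For $u'\ge u$ we have $F(u')\ge(1+\tau_0)^{-(a+b)}F(u)$, and $\PP(U\ge u)\ge(1-u)^{b+c}/C$. Hence $F(u)\le C(1-u)^{-(b+c)/r}$. By \eqref{pq} and $r>p$, we can fix $\gamma\in(0,c/q)$ with $(b+c)/r\le b+\gamma$. Since $1-vB\ge\max(1-v,1-B)$ and $\PP(1-B\le t)\le Ct^b$, we obtain
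\begin{equation}\label{dom}
P^\star F(v)\le C\int_{1-v}^\infty t^{-b-\gamma-1}\,\PP(1-B\le t)\,dt\le C(1-v)^{-\gamma}.
\end{equation}
The right-hand side is in $L^q$, because $\gamma q<c$. By Helly's theorem, a normalized maximizing sequence has a pointwise convergent subsequence. Dominated convergence in the numerator and Fatou's lemma in the denominator show that its limit $F$ lies in $\cK$ and is a maximizer.

Now set $G:=(P^\star F)^{q-1}$ and $\widetilde F:=(PG)^{1/(r-1)}$. Since $\gamma(q-1)<c$, the bound \eqref{dom} gives
\[
PG(u)\le C(1-u)^{-\gamma(q-1)}\,\EE\big[(B')^{-\gamma(q-1)}\big]\le C(1-u)^{-\gamma(q-1)}.
\]
As $r'\gamma(q-1)<p'c/q'=b+c$, we have $0<\|\widetilde F\|_r<\infty$. Put $\eta:=(p-1)/(r-1)<1$. By \eqref{pq} and Lemma~\ref{lm:curv},
\begin{equation}\label{contract}
L\big(\widetilde F^{\frac1{a+b}}\big)
\le\eta L\big((PG)^{\frac1c}\big)
\le\eta L\big(G^{\frac1{b+c}}\big)
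=\eta L\big((P^\star F)^{\frac1a}\big)
\le\eta L\big(F^{\frac1{a+b}}\big).
\end{equation}
In particular, $\widetilde F\in\cK$. As in the power method \cite{Boyd}, two uses of H\"older's inequality give
\begin{equation}\label{holder}
\begin{aligned}
\|P^\star F\|_q\|G\|_{q'}&=\EE[F(U)G(V)]\le\|F\|_r\|PG\|_{r'},\\
\|\widetilde F\|_r\|PG\|_{r'}&=\EE[\widetilde F(U)G(V)]\le\|P^\star\widetilde F\|_q\|G\|_{q'}.
\end{aligned}
\end{equation}
Thus $\cR(F)\le\cR(\widetilde F)$, and maximality forces equality in the first line. It follows that $F$ is almost everywhere a multiple of $\widetilde F$. Replacing $F$ by this multiple does not alter $P^\star F$, and yields \eqref{EL}.
\end{proof}

Since $L$ controls slopes on one side only, we must treat monotone functions separately. We use an obstruction of Kazdan--Warner type \cite{KW}.

\begin{lemma}[Monotone optimizers]\label{lm:KW}
A non-decreasing maximizer of $\cR$ on $\cK$ is constant.
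\end{lemma}
\begin{proof}
Let $F$ be such a maximizer, with $\|F\|_r=1$. For $0\le\tau\le\tau_0$, the function $F_\tau:=w_\tau^{a+b}\cdot F\circ\psi_\tau$ satisfies $L(F_\tau^{1/(a+b)})\le\tau_0$. Put $\delta:=r(a+b)-s>0$, and note that $w_\tau=(1+\tau(1-\psi_\tau))/(1+\tau)$. From \eqref{cov1}, and \eqref{beta} applied to $V$ and to $U$, we get
\begin{align*}
\|P^\star F_\tau\|_q^q&=(1+\tau)^{-(a+b)}\,\|P^\star F\|_q^q,\\
\|F_\tau\|_r^r&=(1+\tau)^{-a-\delta}\,\EE\big[(1+\tau(1-U))^\delta F(U)^r\big].
\end{align*}
Hence $F_\tau\in\cK$. Since $\EE[U]=a/s$,
\[
\frac{d}{d\tau}\Big|_{\tau=0}\log\cR(F_\tau)
=-\frac{a(a+b)}s+\frac ar+\frac\delta r\,\EE[UF(U)^r]
=\frac\delta r\,\mathrm{Cov}\big(U,F(U)^r\big).
\]
By maximality, this is non-positive. For a non-decreasing $F$, that is only possible if $F$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:beta}]
Let $F$ be the maximizer given by Lemma~\ref{lm:opt}. Applying $L$ to the optimality equation \eqref{EL} and using \eqref{contract}, we find
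\[
L\big(F^{\frac1{a+b}}\big)\le\frac{p-1}{r-1}\,L\big(F^{\frac1{a+b}}\big).
\]
This quantity is finite and $r>p$, so it vanishes. By Lemma~\ref{lm:KW}, $F$ is constant, and therefore $\cR\le1$ on $\cK$. Letting $r\downarrow p$ proves \eqref{hyper} for every bounded $F\ge0$ with $L(F^{1/(a+b)})<\infty$. Any $F$ as in the theorem is the increasing limit of the functions
\[
(u+1/j)^{-(a+b)}\min\big(u^{a+b}F(u),\,j\big),\qquad j\ge1,
\]
which are of this type. Monotone convergence finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(i)]
Take $(a,b,c)=(\frac\nu2,\frac k2,\frac{n-k}2)$, so that the two definitions of $p,q$ agree. By polar coordinates, for a random vector $\xi\in\dR^d$,
\begin{equation}\label{student}
\xi\text{ has density}\ \propto(1+|\xi|^2)^{-\frac d2-\alpha}
\quad\Longrightarrow\quad(1+|\xi|^2)^{-1}\sim\Beta(\alpha,d/2).
\end{equation}
Write $f(x)=f_0(x)F(u)$ with $u=(1+|x|^2)^{-1}$. Then $u^{a+b}F(u)=f(x)$ is non-decreasing in $u$, and \eqref{student} with $d=n$ gives $\|f\|_p=\|f_0\|_p\|F\|_p$. Parametrize the plane $y+E$ by $x=y+\sqrt{1+|y|^2}\,\xi$ with $\xi\in E$, and put $v=(1+|y|^2)^{-1}$. Then $u=v/(1+|\xi|^2)$, so \eqref{student} with $d=k$ gives
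\[
Tf(E,y)=Tf_0(E,y)\,P^\star F(v).
\]
Finally, \eqref{student} with $d=n-k$ gives $\|Tf\|_q=\|Tf_0\|_q\|P^\star F\|_q$. Thus \eqref{BL} is exactly \eqref{hyper}.
\end{proof}

\subsection{Integer exponents}

Part (ii) of Theorem~\ref{th:main} follows from part (i) and the next lemma, since $\|f^*\|_p=\|f\|_p$. The lemma is known \cite{Christ84,BL}, and we recall its proof for completeness.

\begin{lemma}[Christ]\label{lm:christ}
Inequality \eqref{rearr} holds for all $q\in\{2,\dots,n+1\}$.
\end{lemma}
\begin{proof}
The Brascamp--Lieb--Luttinger inequality \cite{BLL} states that
\begin{equation}\label{BLL}
\int_{\dR^d}\prod_ih_i(\ell_i(z))\,dz\le\int_{\dR^d}\prod_ih_i^*(\ell_i(z))\,dz
\end{equation}
for finitely many linear forms $\ell_i$ and non-negative functions $h_i$ on $\dR$ vanishing at infinity. Fix a unit vector $e$. Almost every $k$-plane is a graph
\[
\{y'+u+(\beta_0+\beta\cdot u)e: u\in E'\}
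\]
over a $k$-plane $y'+E'$ of $e^\perp$, where $\beta_0\in\dR$ and $\beta\in E'$. Put $J:=\sqrt{1+|\beta|^2}$. Under $dE$, the subspace $E'$ is uniform and the law of $\beta$ is rotation invariant in $E'$. Moreover, $J^{-2}$ is the squared length of the projection of $e$ on $E^\perp$, so it has law $\Beta(\frac{n-k}2,\frac k2)$. By \eqref{student}, $\beta$ has density proportional to $J^{-n}$. Since also $dy=J^{-1}d\beta_0\,dy'$, the quantity $\|Tf\|_q^q$ is a constant multiple of
\[
\iint\int_{(E')^q}\bigg(\int_{\dR\times E'}J^{q-n-1}\prod_{i=1}^qf\big(y'+u_i+(\beta_0+\beta\cdot u_i)e\big)\,d\beta_0\,d\beta\bigg)du_1\cdots du_q\,dy'\,dE'.
\]
The weight $J^{q-n-1}$ is either constant or a mixture of indicators of centered balls in $\beta$, and each ball is a countable intersection of symmetric slabs. By \eqref{BLL}, Steiner symmetrization of $f$ in the direction $e$ does not decrease the inner integral. A suitable sequence of Steiner symmetrizations converges to $f^*$ in $L^1$ (see \cite{Baernstein}), and \eqref{rearr} follows.
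\end{proof}

\subsection{Exponents up to $1+n/2$}

Let $\Pi_E$ denote the orthogonal projection on $E$. For a symmetric matrix $A$, let $A_E$ be the operator $\Pi_EA$ acting on $E$. We need a classical identity \cite{FT}.

\begin{lemma}\label{lm:FT}
If $A$ is positive definite, then $\int_\cG(\det A_E)^{-n/2}\,dE=(\det A)^{-k/2}$.
\end{lemma}
\begin{proof}
By the linear Blaschke--Petkantschin formula,
\[
\int_{(\dR^n)^k}e^{-\sum_ix_i\cdot Ax_i}\,dx
=c_{n,k}\int_\cG\int_{E^k}e^{-\sum_ix_i\cdot A_Ex_i}\,|{\det}_E(x_1,\dots,x_k)|^{n-k}\,dx\,dE.
\]
Linear changes of variables show that the left-hand side is a constant multiple of $(\det A)^{-k/2}$, and the inner integral on the right a constant multiple of $(\det A_E)^{-n/2}$. Taking $A=I$ identifies the constant.
\end{proof}

We also use two facts from optimal transport \cite{Brenier,McCann}, in which $D^2$ denotes the Hessian in the sense of Alexandrov. First, if $\rho_0,\rho_1$ are compactly supported probability densities on $\dR^n$, there is a convex function $\varphi\colon\dR^n\to\dR$ such that $\rho_0=\rho_1(\nabla\varphi)\det D^2\varphi$ almost everywhere on $\{\rho_0>0\}$. Second, for every convex $\phi\colon\dR^k\to\dR$ and every Borel function $h\ge0$,
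\begin{equation}\label{area}
\int_{\dR^k}h(\nabla\phi)\det D^2\phi\le\int_{\dR^k}h.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:main}(iii)]
The assumption on $q$ means that $\nu\ge2$. Normalize $\|f\|_p=1$, and let $\omega(z):=(1-|z|^2)^{\nu/2-1}$ for $|z|<1$ and $\omega(z):=0$ otherwise. By \eqref{Z}, $\omega/Z_n$ is a probability density. Hence there is a convex $\varphi$ such that, almost everywhere on $\{f>0\}$,
\begin{equation}\label{MA}
Z_nf^p=\omega(\nabla\varphi)\det D^2\varphi.
\end{equation}
At the points where $\varphi$ is twice differentiable, define
\[
j(x,E):=\omega\big(\Pi_E\nabla\varphi(x)\big)\det\big(D^2\varphi(x)\big)_E.
\]
The restriction of $\varphi$ to a plane $y+E$ is convex, and at such points it has gradient $\Pi_E\nabla\varphi$ and Hessian $(D^2\varphi)_E$. By Fubini's theorem, \eqref{area} and \eqref{Z}, for every $E$ and almost every $y$,
\begin{equation}\label{plane}
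\int_{y+E}j(x,E)\,dx\le Z_k.
\end{equation}

Next, fix $x$ with $f(x)>0$ at which \eqref{MA} holds. Put $z:=\nabla\varphi(x)$, $A:=D^2\varphi(x)$ and $M:=I-zz^\top$. By \eqref{MA}, both $A$ and $M$ are positive definite. Since $\det M_E=1-|\Pi_Ez|^2$,
\[
j(x,E)^{-\frac n\nu}=\big[(\det A_E)^{-\frac n2}\big]^{\frac2\nu}\,\big[(\det M_E)^{-\frac n2}\big]^{1-\frac2\nu}.
\]
The two outer exponents are non-negative because $\nu\ge2$. H\"older's inequality, Lemma~\ref{lm:FT} and \eqref{MA} therefore give
\begin{equation}\label{pencil}
\int_\cG j(x,E)^{-\frac n\nu}\,dE\le\big(\omega(z)\det A\big)^{-\frac k\nu}=\big(Z_nf(x)^p\big)^{-\frac k\nu}.
\end{equation}

Now apply H\"older's inequality on each plane. By \eqref{plane} and $q-1=n/\nu$,
\[
Tf(E,y)^q\le Z_k^{\,n/\nu}\int_{(y+E)\cap\{f>0\}}f(x)^q\,j(x,E)^{-\frac n\nu}\,dx.
\]
Integrating over $y$ and $E$, and using \eqref{pencil}, we get
\[
\|Tf\|_q^q\le Z_k^{\,n/\nu}Z_n^{-k/\nu}\int_{\dR^n}f^{\,q-pk/\nu}.
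\]
Since $q-pk/\nu=p$, the right-hand side equals $C_\star^q$.
\end{proof}

\subsection{Hyperplanes}

Let $\sigma$ be the uniform probability measure on the sphere $S^{n-1}$. For $\beta>0$ and a finite measure $\mu$ on $S^{n-1}$, set
\[
D_\beta(\mu):=\int|\det(\theta_1,\dots,\theta_n)|^\beta\,\mu(d\theta_1)\cdots\mu(d\theta_n).
\]
We need a lower bound and an upper bound on this functional. The lower bound is Busemann's random simplex inequality \cite{Busemann}, in its form for general sets; see \cite{Gardner}.

\begin{lemma}\label{lm:simplex}
For every continuous $h\ge0$ on $S^{n-1}$,
\[
D_\nu\big(h^{1+\nu/n}\sigma\big)\ge D_\nu(\sigma)\Big(\int h\,d\sigma\Big)^{n+\nu}.
\]
\end{lemma}
\begin{proof}
Among compact sets $K$ of given volume, $\int_{K^n}|\det(x_1,\dots,x_n)|^\nu dx$ is minimized by the centered ball. Indeed, the determinant is a linear form in the coordinates of $x_1,\dots,x_n$ along any fixed direction. So by \eqref{BLL}, Steiner symmetrization of $K$ does not decrease the volume of $K^n\cap\{|\det|\le t\}$, for any $t>0$. Apply this to $K=\{\rho\theta:0\le\rho\le h(\theta)^{1/n}\}$ and integrate in polar coordinates.
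\end{proof}

Maximization problems for $D_\beta$ are studied in \cite{Bilyk}. The bound we need follows from the theory of log-concave polynomials.

\begin{lemma}\label{lm:lorentz}
If $0<\beta\le2$, then $D_\beta(\mu)\le D_\beta(\sigma)\,\mu(S^{n-1})^n$.
\end{lemma}
\begin{proof}
We use two results on homogeneous multi-affine polynomials with non-negative coefficients \cite{ALOV,BH}. If such a polynomial is real stable, then it is strongly log-concave. If it is strongly log-concave, it remains so when every coefficient is raised to a fixed power in $(0,1]$.

Let $\theta_1,\dots,\theta_N$ be unit vectors spanning $\dR^n$. By the Cauchy--Binet formula,
\[
\sum_{|S|=n}\det\big((\theta_i)_{i\in S}\big)^2\prod_{i\in S}t_i=\det\Big(\sum_{i=1}^Nt_i\,\theta_i\theta_i^\top\Big),
\]
and the right-hand side is real stable. Raising the coefficients to the power $\beta/2$ shows that $t\mapsto D_\beta(\sum_it_i\delta_{\theta_i})$ is log-concave on $[0,\infty)^N$. Since $D_\beta$ is weakly continuous, it is log-concave on the set of probability measures on $S^{n-1}$.

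By homogeneity, we may assume that $\mu$ is a probability measure. The set of probability measures $\mu'$ with $D_\beta(\mu')\ge D_\beta(\mu)$ is then convex and weakly closed. It contains all rotations of $\mu$, so it contains their average $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(iv)]
By parts (ii) and (iii), we may assume that $1<\nu<2$. Here $p'=n+\nu$ and $q'=1+\nu/n$. Parametrize hyperplanes as $\{x:x\cdot\theta=t\}$, with the measure $dt\,\sigma(d\theta)$. By duality, it suffices to prove $\|T^*g\|_{p'}\le C_\star\|g\|_{q'}$ for continuous, compactly supported $g\ge0$ on $S^{n-1}\times\dR$, where
\[
T^*g(x):=\int g(\theta,x\cdot\theta)\,\sigma(d\theta).
\]
For each $x$, Lemma~\ref{lm:simplex} gives
\[
D_\nu(\sigma)\,T^*g(x)^{n+\nu}\le\int|\det(\theta_1,\dots,\theta_n)|^\nu\prod_{i=1}^ng(\theta_i,x\cdot\theta_i)^{q'}\,\sigma(d\theta_i).
\]
We integrate over $x$, using the variables $t_i=x\cdot\theta_i$. The Jacobian removes one power of the determinant. Setting $m(\theta):=\int g(\theta,t)^{q'}dt$ and applying Lemma~\ref{lm:lorentz}, we obtain
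\[
D_\nu(\sigma)\,\|T^*g\|_{p'}^{n+\nu}\le D_{\nu-1}(m\sigma)\le D_{\nu-1}(\sigma)\,\|g\|_{q'}^{n+\nu}.
\]
It remains to identify the constant. The absolute determinant of a standard Gaussian matrix is a product of independent chi variables with $1,\dots,n$ degrees of freedom. Dividing by the lengths of the columns, which are independent of their directions, gives
\[
D_\beta(\sigma)=\bigg(\frac{\Gamma(\frac n2)}{\Gamma(\frac{n+\beta}2)}\bigg)^n\prod_{i=1}^n\frac{\Gamma(\frac{i+\beta}2)}{\Gamma(\frac i2)}.
\]
The ratio of the two products telescopes, and by \eqref{Z},
\[
\frac{D_{\nu-1}(\sigma)}{D_\nu(\sigma)}
=\frac{\Gamma(\frac\nu2)\,\Gamma(\frac{n+\nu}2)^{n-1}}{\Gamma(\frac{n-1+\nu}2)^n}
=\frac{Z_{n-1}^{\,n}}{Z_n^{\,n-1}}=C_\star^{\,n+\nu}.\qedhere
\]
\end{proof}

\section{Applications}

\subsection{Dirichlet distributions}

We return to the setting of Theorem~\ref{th:beta}. Let $\rho$ be the law of $(U,V)$, and let $H(\cdot\,|\,\cdot)$ denote relative entropy. When $b\ge1$, the monotonicity assumption can be removed. In particular, \eqref{BL} holds for all radial functions when $k\ge2$.

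\begin{corollary}\label{co:dirichlet}
Let $a,c>0$ and $b\ge1$. Then \eqref{hyper} holds for all $F\in L^p$. Moreover, every probability measure $\mu$ on $(0,1)^2$, with marginals $\mu_U$ and $\mu_V$, satisfies
\[
(a+b)\,H(\mu_U\,|\,\rho_U)+(b+c)\,H(\mu_V\,|\,\rho_V)\le(a+b+c)\,H(\mu\,|\,\rho).
\]
Equality holds when $d\mu/d\rho$ is proportional to $(1+\tau u)^{-(a+b)}(1+\tau v)^{-(b+c)}$ with $\tau>-1$.
\end{corollary}
\begin{proof}
It suffices to treat bounded $F\ge0$ with $\|F\|_p>0$. Since $b\ge1$, the function
\[
v^aP^\star F(v)=\frac{\Gamma(a+b)}{\Gamma(a)\Gamma(b)}\int_0^vF(u)\,u^{a-1}(1-u/v)^{b-1}\,du
\]
is non-decreasing. So is $v^{b+c}G(v)$, where $G:=(P^\star F)^{q-1}$. Applying Lemma~\ref{lm:curv} to $(v+1/j)^{-(b+c)}v^{b+c}G(v)$ and letting $j\to\infty$ shows that $u^cPG(u)$ is non-decreasing. Thus Theorem~\ref{th:beta} applies to $\widetilde F:=(PG)^{1/(p-1)}$, and \eqref{holder} with $r=p$ gives \eqref{hyper} for $F$.

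For the entropy inequality, assume $H(\mu\,|\,\rho)<\infty$, and now let $F^p$ and $G^{q'}$ be the densities of $\mu_U$ and $\mu_V$ with respect to $\rho_U$ and $\rho_V$. By the Gibbs variational principle, as in \cite{CCE},
\[
H(\mu\,|\,\rho)\ge\tfrac1pH(\mu_U\,|\,\rho_U)+\tfrac1{q'}H(\mu_V\,|\,\rho_V)-\log\EE[F(U)G(V)].
\]
The expectation is at most $1$ by \eqref{hyper}, and multiplying by $s$ gives the claim. For the stated measures, Lemma~\ref{lm:proj} shows that $d\mu/d\rho=F(u)G(v)$, so equality holds.
\end{proof}

\subsection{Fractional Hardy inequalities}

Let $\mathrm B$ be Euler's Beta function, and consider the Erd\'elyi--Kober fractional integral
\[
Ih(t):=\frac1{\mathrm B(a,b)}\int_0^1h(tx)\,x^{a-1}(1-x)^{b-1}\,dx.
\]
For $b=1$, the following result is Bliss's inequality \cite{Bliss}, up to a change of variables.

\begin{corollary}
Let $a,c>0$, $b\ge1$, and let $p,q$ be as in Theorem~\ref{th:beta}. For measurable $h\ge0$,
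\[
\bigg(\int_0^\infty Ih(t)^q\,\frac{t^{a+b-1}\,dt}{\mathrm B(a+b,c)}\bigg)^{1/q}
\le\bigg(\int_0^\infty h(t)^p\,\frac{t^{a-1}\,dt}{\mathrm B(a,b+c)}\bigg)^{1/p},
\]
with equality for $h(t)=(1+t)^{-(a+b)}$.
\end{corollary}
\begin{proof}
Take $F(u)=(1-u)^{-(a+b)}h(\frac u{1-u})$. By \eqref{beta} with $\tau=-v$, we have $P^\star F(v)=(1-v)^{-a}Ih(\frac v{1-v})$. The two sides above are then $\|P^\star F\|_q$ and $\|F\|_p$, so Corollary~\ref{co:dirichlet} applies. The stated extremizer corresponds to $F=1$.
\end{proof}

\subsection{Entropy along dependent directions}

Let $X$ be a random vector in $\dR^n$ and $E$ a random element of $\cG$, and put $Y:=\Pi_{E^\perp}X$. Write $\mathsf h$ for differential entropy with respect to the Lebesgue measures and $dE$. If $E$ is uniform and independent of $X$, Shearer's inequality gives $n\,\mathsf h(\Pi_EX\mid E,Y)\le k\,\mathsf h(X)$. In general, let $\mathcal I$ be the relative entropy of the law of $(X,E)$ with respect to the product of the law of $X$ and $dE$.

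\begin{corollary}
Let $\nu\ge1$, and suppose that $\nu\ge2$, or that $n/\nu$ is an integer, or that $k=n-1$. If $\mathsf h(X)$, $\mathsf h(E,Y)$ and $\mathcal I$ are finite, then
\[
n\,\mathsf h(\Pi_EX\mid E,Y)\le k\,\mathsf h(X)+\nu\,\mathcal I+\log\big(Z_k^{\,n}/Z_n^{\,k}\big).
\]
\end{corollary}
\begin{proof}
Let $f^p$ and $g^{q'}$ be the densities of $X$ and $(E,Y)$. By Theorem~\ref{th:main} and H\"older's inequality, $\iint f(x)\,g(E,\Pi_{E^\perp}x)\,dx\,dE\le C_\star$. Jensen's inequality then gives
\[
\mathsf h(X,E)\le\tfrac1p\,\mathsf h(X)+\tfrac1{q'}\,\mathsf h(E,Y)+\log C_\star.
\]
Multiply by $n+\nu$ and use $\mathsf h(X,E)=\mathsf h(X)-\mathcal I=\mathsf h(E,Y)+\mathsf h(\Pi_EX\mid E,Y)$.
\end{proof}

\end{document}
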